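# FPT 3-Approximation of Generalised Hypertree Width for Bounded Multi-Intersection Hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under standard assumptions, generalised hypertree width (ghw) has no fixed-parameter tractable (FPT) approximation on arbitrary hypergraphs. When any two edges share at most $d$ vertices, an FPT algorithm of Lanzinger and Razgon finds a decomposition of width $O(k^2(k+d))$ or concludes that the width exceeds $k$. Korchemna et al. later obtained width $\tilde O(dk^2)$ in polynomial time.

We give an FPT algorithm that achieves width $3k-1$. It applies more generally when any $c$ edges share at most $d$ vertices, with $k$, $c$ and $d$ as parameters. For fractional hypertree width we obtain width $3k+\varepsilon$ on the same hypergraphs, and width $36k^2$ on all hypergraphs with $k$ as the only parameter. We also show that an error linear in $k$ is unavoidable: achieving width $k+o(k)$ is W[$t$]-hard for every $t$, even on graphs.

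## 1 Introduction

A tree decomposition arranges the vertices of a hypergraph $H$ in overlapping *bags* along a tree. Its *generalised hypertree width* (ghw) is the largest number of edges needed to cover a bag, and $\mathrm{ghw}(H)$ is the minimum over all decompositions. Allowing fractional covers gives *fractional hypertree width* (fhw). Conjunctive queries and constraint satisfaction problems can be solved in polynomial time from a decomposition in which either width is bounded. The width enters the exponent of the running time, so the quality of the decomposition matters a great deal.

Approximating ghw is at least as hard as approximating Set-Cover [9]. Hence no FPT approximation exists in general unless FPT = W[1] [12]. A natural restriction is to *$(c,d)$-hypergraphs*, in which any $c\ge 2$ distinct edges have at most $d$ common vertices. On these, Set-Cover is FPT (see [7]). We consider the following problem.

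> **$f$-ApproxGHW**
> *Input:* A $(c,d)$-hypergraph $H$ and an integer $k\ge1$.
> *Parameters:* $k$, $c$ and $d$.
> *Output:* A tree decomposition of $H$ whose ghw is at most $f(k,c,d)$. The answer **Reject** is also allowed if $\mathrm{ghw}(H)>k$.

Lanzinger and Razgon [14] showed that the problem is FPT for $c=2$ and $f=4k(3k+d+1)(2k-1)$. They asked whether the cubic bound can be lowered, whether $c>2$ can be handled, and whether there is a corresponding algorithm for fhw. Our main theorem answers the first two questions, with a ratio that depends on none of the parameters.

**Theorem 1.** *$(3k-1)$-ApproxGHW can be solved deterministically in time $2^{O(k^4(c+d)^2\log(k+1))}\,\mathrm{poly}(H)$.*

The same algorithm answers the third question.

**Theorem 2.** *Given a $(c,d)$-hypergraph $H$ and rationals $k\ge1$ and $0<\varepsilon\le1$, one can find a tree decomposition of fhw at most $3k+\varepsilon$ or conclude that $\mathrm{fhw}(H)>k$, in FPT time parameterised by $\lceil k\rceil$, $c$, $d$ and $\lceil1/\varepsilon\rceil$.*

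A variant needs no assumption on intersections.

**Theorem 3.** *Given any hypergraph $H$ and an integer $k\ge1$, one can find a tree decomposition of fhw at most $36k^2$ or conclude that $\mathrm{fhw}(H)>k$, in time $2^{O(k^3\log(k+1))}\,\mathrm{poly}(H)$.*

Finally, the error in Theorems 1 and 2 has the right order of magnitude. This holds already for graphs, which are $(2,1)$-hypergraphs.

**Theorem 4.** *Let $\delta:\mathbb N\to\mathbb N$ be computable with $\delta(k)/k\to0$. For a graph $H$ and parameter $k$, distinguishing $\mathrm{ghw}(H)\le k$ from $\mathrm{fhw}(H)>k+\delta(k)$ is W[$t$]-hard for every $t$.*

We keep the outer design of [14]: iterative compression, the Robertson–Seymour recursion [18], and a divide-and-conquer search for separators along a known decomposition. The main new ingredient is a Helly-type theorem for separators made of cliques (Theorem 12). It lets us solve the separator problem *exactly*, where [14] loses a factor $(3k+d+1)(2k-1)$.

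**Related Work.** The closest result after [14] is due to Korchemna, Lokshtanov, Saurabh, Surianarayanan and Xue [13]. On $(2,d)$-hypergraphs they reach ghw $O(dk^2\log k\log(dk))$ and fhw $O(dk^2\log k)$ in polynomial time. On arbitrary $n$-vertex hypergraphs they reach fhw $O(k\log k\log n)$ in polynomial time, and $O(k\log^2k)$ in time $n^k\,\mathrm{poly}(H)$, improving on Marx [16]. We know of no earlier FPT algorithm whose ratio is bounded in terms of the parameters, either for ghw with $c>2$ or for unrestricted fhw.

If the exponent may depend on $k$, then ghw can be computed exactly for fixed $c$ and $d$ [10], and width $3k+1$ is attainable on all hypergraphs [1]. Constant ratios were known in FPT time for bounded rank [17], and in polynomial time when the incidence graph excludes a minor [8]. In both cases the constant depends on the class. Lanzinger, Razgon and Unterberger [15] compute ghw and fhw exactly in FPT time parameterised by width, rank and maximum degree. Theorem 4 shows that the degree cannot be omitted there unless FPT = W[1].

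On graphs, ghw is within a factor of two of treewidth plus one. A recent preprint of Bonnet [3] on treewidth therefore excludes a polynomial-time version of Theorem 1 unless P = NP.

Our algorithm uses the intersection bound only through the semi-ladder index. This index was applied to covering problems by Fabiański, Pilipczuk, Siebertz and Toruńczyk [7] and by Guillemot [11]. The proof of Theorem 3 also borrows from the algorithm of Dallard, Fomin, Golovach, Korhonen and Milanič [5] for tree-independence number, as explained in Appendix A.

**Structure of the paper.** Section 2 fixes notation. Section 3 states the intermediate results and derives Theorem 1 from them. Section 4 gives the algorithms and their analysis. Section 5 proves the combinatorial statements and Theorem 2, and Section 6 lists open questions. Theorems 3 and 4 are proved in the appendices.

## 2 Preliminaries

Let $[n]=\{1,\dots,n\}$, and let $\log$ denote the binary logarithm. A *weak partition* is a partition whose parts may be empty. Hypergraphs have no isolated vertices. The *primal graph* of $H$ joins two vertices if they share an edge. We write $N(C)$ for the open neighbourhood of a vertex set $C$, and we count the empty set as a clique.

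The *trace* of a set family $\mathcal E$ on a set $U$ is $\mathcal E|_U=\{e\cap U: e\in\mathcal E\}$. The induced subhypergraph $H[U]$ has vertex set $U$ and edge set $E(H)|_U\setminus\{\emptyset\}$.

A *tree decomposition* (TD) of $H$ is a pair $(T,\mathbf B)$, where $T$ is a tree and $\mathbf B(t)\subseteq V(H)$ for each node $t$. Every edge must lie in some bag, and for every vertex $v$ the nodes whose bags contain $v$ must form a non-empty subtree $T_v$. For a set $X$ of nodes, $\mathbf B(X)$ is the union of their bags. Pairwise intersecting subtrees of a tree have a common node (the *Helly property*). Consequently every clique lies in a bag, and $H$ has the same TDs as its primal graph.

For an integer $\theta\ge1$, a *$\theta$-cover* of $U\subseteq V(H)$ is a multiset of edges in which every vertex of $U$ occurs at least $\theta$ times. Let $\rho_\theta(U)$ be the least size of a $\theta$-cover. Let $\rho^*(U)$ be the least total weight of a *fractional cover*, that is, a non-negative weighting of the edges that gives every vertex of $U$ incident weight at least $1$.

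Minimising the largest $\rho_\theta$-value of a bag over all TDs defines $\mathrm{ghw}_\theta(H)$, and $\mathrm{ghw}=\mathrm{ghw}_1$. Using $\rho^*$ instead defines $\mathrm{fhw}(H)$. The cover numbers of $U$ are the same in every induced subhypergraph containing $U$. Hence none of these widths increases on passing to an induced subhypergraph.

A *separation* of a graph $G$ is a weak partition $(S;V_1,V_2,V_3)$ of $V(G)$ with no edge between distinct sets $V_j$. The next lemma is standard.

**Lemma 5.** *Let $(T,\mathbf B)$ be a TD of a graph $G$. The following objects can be found in polynomial time.*

1. *Given non-negative node weights of total $w$: a node $t$ and a weak partition $D_1,D_2,D_3$ of $V(T)\setminus\{t\}$ into sets of weight at most $w/2$, with the following properties for $V_j=\mathbf B(D_j)\setminus\mathbf B(t)$. The tuple $(\mathbf B(t);V_1,V_2,V_3)$ is a separation, and only nodes of $D_j$ have bags meeting $V_j$.*
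2. *Given cliques with non-negative weights of total $w$: a separation $(\mathbf B(t);V_1,V_2,V_3)$ in which each $V_j$ is met by cliques of total weight at most $w/2$.*

*Proof.* Choose $t$ so that every component of $T-t$ has weight at most $w/2$. Treat each component as a group. While there are at least four groups, merge the two lightest; together they weigh at most $w/2$. A vertex outside $\mathbf B(t)$ occurs in only one component of $T-t$, which gives (1). For (2), put the weight of each clique on a node whose bag contains it, and apply (1). ∎

Let $\mathbf A=(A_1,A_2,A_3)$ be a triple of vertex sets, not necessarily disjoint. Their elements are *terminals*. A *conflict path* is a path from $A_a$ to $A_b$ with $a\ne b$. A single vertex of $A_a\cap A_b$ is such a path. An *$\mathbf A$-separator* is a vertex set that meets every conflict path; it may contain terminals. When we pass to an induced subgraph, we restrict terminals and bags without changing notation.

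**Lemma 6.** *Let $G$ be a graph with terminals $\mathbf A$.*

1. *A set $S$ is an $\mathbf A$-separator if and only if there is a separation $(S;C_1,C_2,C_3)$ with $A_a\subseteq C_a\cup S$ for all $a\in[3]$.*
2. *Every conflict path contains a conflict path with no inner terminal.*
3. *Let $(Y;V_1,V_2,V_3)$ be a separation in which $Y$ consists of terminals, and let $K\subseteq Y$. If $S_j$ is an $\mathbf A$-separator of $G[V_j\cup(Y\setminus K)]$ for each $j\in[3]$, then $K\cup S_1\cup S_2\cup S_3$ is an $\mathbf A$-separator of $G$.*

*Proof.* Both conditions in (1) say that each component of $G-S$ meets at most one of the sets $A_a$. For (2), an inner terminal divides a conflict path into two shorter paths, at least one of which is a conflict path. For (3), take a conflict path that avoids $K$ and has no inner terminal. Its vertices outside $Y$ form a subpath, so they lie in a single $V_j$. The path therefore meets $S_j$. ∎

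## 3 High-level Overview of the Algorithm

We first isolate the property of $(c,d)$-hypergraphs that we need.

**Definition 7.** A *semi-ladder* of length $h\ge0$ in a set family $\mathcal E$ consists of elements $v_1,\dots,v_h$ and sets $e_1,\dots,e_{h+1}\in\mathcal E$ such that $v_i\notin e_i$, and $v_i\in e_j$ whenever $i<j$. The *index* $\mathrm{sl}(\mathcal E)$ is the largest such length, with $\mathrm{sl}(\emptyset)=0$.

**Lemma 8.**

1. *Taking subfamilies and traces does not increase the index.*
2. *If $v$ lies in some but not all members of $\mathcal E$, then $\mathrm{sl}(\{e\in\mathcal E:v\in e\})<\mathrm{sl}(\mathcal E)$.*
3. *Every $(c,d)$-hypergraph $H$ satisfies $\mathrm{sl}(E(H))\le c+d-1$.*

Theorem 1 is thus the case $\theta=1$, $\ell=c+d-1$ of the next statement. Larger values of $\theta$ are needed only for Theorem 2.

**Theorem 9.** *Given integers $k,\ell,\theta\ge1$ and a hypergraph $H$ with $\mathrm{sl}(E(H))\le\ell$, one can find a TD with a $\theta$-cover of size at most $3k-1$ for every bag, or conclude that $\mathrm{ghw}_\theta(H)>k$. The running time is $2^{O(k^4\ell^2\log(k+1))}\,\mathrm{poly}(H)$.*

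Iterative compression lets us assume that a slightly worse decomposition is at hand.

> **Compress**
> *Input:* $H,k,\ell,\theta$ as in Theorem 9, and a TD of $H$ with a $1$-cover of size at most $3k$ for every bag.
> *Parameters:* $k$ and $\ell$.
> *Output:* A TD with at most $|V(H)|$ nodes and a $\theta$-cover of size at most $3k-1$ for every bag. **Reject** is also allowed if $\mathrm{ghw}_\theta(H)>k$.

**Theorem 10.** *Compress can be solved in time $2^{O(k^4\ell^2\log(k+1))}$ times a polynomial in the input size.*

*Proof of Theorem 9.* Enumerate the vertices as $v_1,\dots,v_n$ and put $H_i=H[\{v_1,\dots,v_i\}]$. By Lemma 8, each $E(H_i)$ has index at most $\ell$. Start with a single empty bag for $H_0$. Given the output for $H_{i-1}$, insert $v_i$ into all bags, lift the covers to $H_i$, and add an edge containing $v_i$ to each cover. The result is an input of Compress for $H_i$. A rejection implies $\mathrm{ghw}_\theta(H)\ge\mathrm{ghw}_\theta(H_i)>k$. Otherwise the last output is the required TD. ∎

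We reduce Compress to a separator problem in which every edge of the solution is chosen from its own list. Given set families $(\mathcal E_i)_{i\in I}$, called *lists*, a *selection* is a tuple $\mathbf e=(e_i)_{i\in I}$ with $e_i\in\mathcal E_i$. It determines the set
$$S(\mathbf e)=\{v: v\in e_i\text{ for at least }\theta\text{ indices }i\in I\}.$$
For $\theta=1$, this is the union of the selected sets.

> **ListSep**
> *Input:* A graph $G$ with terminals $\mathbf A$; integers $k,\ell,p,\theta\ge1$; lists $(\mathcal E_i)_{i\in I}$ of cliques of $G$ with $|I|\le k$ and $\mathrm{sl}(\mathcal E_i)\le\ell$; a TD of $G$ with a weak partition of every bag into $p$ cliques.
> *Parameters:* $k$, $\ell$ and $p$.
> *Output:* A *solution*, that is, a selection $\mathbf e$ for which $S(\mathbf e)$ is an $\mathbf A$-separator, or **Reject** if there is none.

**Theorem 11.** *ListSep can be solved in time $2^{O(pk+k^4\ell^2\log(k+1))}$ times a polynomial in the input size.*

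The algorithm cuts $G$ at a central bag $Y$. If all selected sets reach into the same side of $Y$, it can discard half of the candidates. Otherwise each side involves fewer lists, and can be handled by induction. The difficulty is that the sides interact through $Y$: a set chosen on one side may delete vertices of $Y$ that another side needs deleted. Since $Y$ can be arbitrarily large, we cannot guess these vertices directly.

We find them one at a time. If every side can be solved without deleting further vertices of $Y$, we are done. If some side cannot, we take a minimal set $Z\subseteq Y$ whose presence makes that side unsolvable. Every solution must delete a vertex of $Z$, so we branch on $Z$. Lemma 8(2) bounds the depth of this branching, and the following theorem bounds its width. Put
$$q=k^2+1,\qquad s=9\,q^{\,q(\ell+3)}.$$

**Theorem 12.** *Consider an instance of ListSep, and let $Z$ be a set of terminals disjoint from all members of all lists. Suppose that there is no solution in $G$, but that for every $z\in Z$ there is a solution in $G-z$. Then $|Z|<s$.*

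**Example 13.** The bound on the index is necessary. Take a clique $\{y,u_1,\dots,u_n\}$ and attach a pendant vertex $z_i$ to each $u_i$. Let $Z=\{z_1,\dots,z_n\}$, $\mathbf A=(Z,\{y\},\emptyset)$ and $\theta=1$. Use one list, consisting of the sets $\{u_j:j\ne i\}$ for $i\in[n]$. There is no solution, but removing any $z_i$ creates one. Here $|Z|=n$ and the list has index $n-1$.

## 4 Algorithmic Details

### 4.1 Compression with Three-Way Separators (Theorem 10)

Let $G$ be the primal graph of $H$. The given covers yield a weak partition of every input bag into $p=3k$ cliques. All calls to ListSep use restrictions of this TD.

Algorithm 1 receives a non-empty connected set $C$ and a $\theta$-cover $\mu$ of $W=N(C)$ with $|\mu|\le2k-1$. It builds a rooted TD of $G[C\cup W]$ whose root bag contains $W$. Copies of an edge in a multiset are treated as distinct elements, and $+$ denotes the sum of multisets.

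> **Algorithm 1:** *Decompose*$(C,\mu)$
> 1. For each $v\in C$ and each weak partition $\mu_0,\mu_1,\mu_2,\mu_3$ of $\mu$ with $|\mu_1|,|\mu_2|,|\mu_3|\le k-1$, solve ListSep on $G[C\cup W]$. Use $k$ copies of the list $E(H[C\cup W])$ and the terminals $A_a=\{v\}\cup\big(W\cap\bigcup(\mu_0+\mu_a)\big)$ for $a\in[3]$.
> 2. If all these calls reject, stop the whole computation with **Reject**.
> 3. Fix a successful call with solution $\mathbf e$. Put $X=S(\mathbf e)$, and lift $\mathbf e$ to a multiset $\lambda$ of $k$ edges of $H$.
> 4. Create a root with bag $W\cup X$ and $\theta$-cover $\mu+\lambda$.
> 5. For each component $C'$ of $G[C\setminus X]$, choose $a\in[3]$ such that $\mu_a+\lambda$ is a $\theta$-cover of $N(C')$. Attach *Decompose*$(C',\mu_a+\lambda)$ below the root.

*Proof of Theorem 10.* We run *Decompose*$(C,\emptyset)$ for every component $C$ of $G$ and join the resulting trees into one.

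*Rejection is correct.* Suppose that $\mathrm{ghw}_\theta(H)\le k$. Take a TD $(T,\mathbf B)$ of $H[C\cup W]$ whose bags satisfy $\rho_\theta\le k$. Since $C$ is connected, the nodes whose bags meet $C$ form a subtree $T_C$. Every $x\in C\cup W$ lies in $C$ or has a neighbour there, so $T_x$ meets $T_C$. By the Helly property, $T_x\cap T_y\cap T_C\ne\emptyset$ for all adjacent $x,y\in C\cup W$. Hence the restriction to $T_C$ is still a TD of $G[C\cup W]$.

Apply Lemma 5(2) to this TD and the cliques $e\cap W$ for $e\in\mu$, each with weight $1$. We obtain a separation $(S;V_1,V_2,V_3)$ with $\rho_\theta(S)\le k$ and $S\cap C\neq\emptyset$. For $a\in[3]$, let $\mu_a$ consist of the $e\in\mu$ for which $e\cap W$ meets $V_a$. Let $\mu_0$ be the rest of $\mu$. For $a\in[3]$ we have $|\mu_a|\le\lfloor(2k-1)/2\rfloor=k-1$.

Choose $v\in S\cap C$. Then $A_a\subseteq V_a\cup S$ for all $a$, so $S$ is an $\mathbf A$-separator. A $\theta$-cover of $S$, padded to size $k$, is a selection $\mathbf e$ with $S(\mathbf e)\supseteq S$. Thus some call in Line 1 succeeds.

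*Line 5 is well defined.* We have $N(C')\subseteq W\cup X$, and $\lambda$ is a $\theta$-cover of $X$. Let $D$ be the component of $G[C\cup W]-X$ that contains $C'$. Since $X$ is an $\mathbf A$-separator, there is an $a\in[3]$ such that $D$ avoids both sets $A_b$ with $b\ne a$.

Every $u\in N(C')\setminus X$ lies in $W\cap D$. All edges of $\mu$ that contain $u$ therefore belong to $\mu_a$, since any other edge would put $u$ into some $A_b$ with $b\ne a$. So $\mu_a+\lambda$ is a $\theta$-cover of $N(C')$. Its size is at most $2k-1$, as the recursive call requires.

*The output is correct.* Each edge of $G[C\cup W]$ lies in $W\cup X$ or in one of the sets $C'\cup N(C')$. The bags below the root that are built for $C'$ share only vertices of $N(C')$ with the remaining bags. These vertices lie in the root bag and in the bag of its corresponding child. By induction we obtain a TD, and its covers have size $|\mu|+k\le3k-1$.

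*Running time.* The vertex $v$ is itself a conflict path, so $v\in X\cap C$. The sets $C'$ are therefore disjoint subsets of $C\setminus\{v\}$. Hence there are at most $|V(H)|$ calls in total, each creating one node. Each call solves at most $4^{2k}|V(H)|$ instances of ListSep, and Theorem 11 gives the time bound. ∎

### 4.2 Finding Exact Separators in FPT Time (Theorem 11)

The values $k,\ell,p,\theta$ stay fixed during the recursion. The TD and its clique partitions are restricted to the current graph. The *size* of an instance is $M=\sum_{i\in I}|\mathcal E_i|$.

> **Algorithm 2:** *Sep*$(G,\mathbf A,(\mathcal E_i)_{i\in I})$
> 1. If some list is empty, return **Reject**. If $I=\emptyset$, return the empty selection if $G$ has no conflict path, and **Reject** otherwise.
> 2. Apply Lemma 5(2), with weight $1$ for each member of each list, to obtain a separation $(Y;V_1,V_2,V_3)$ in which $Y$ is a bag.
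> 3. Put $\mathcal E_i^0=\{e\in\mathcal E_i:e\subseteq Y\}$ and $\mathcal E_i^j=\{e\in\mathcal E_i:e\cap V_j\ne\emptyset\}$ for $j\in[3]$.
> 4. For each $j\in[3]$, run *Sep*$(G,\mathbf A,(\mathcal E_i^j)_{i\in I})$.
> 5. Consider each map $\sigma:I\to\{0,1,2,3\}$ with $\sigma^{-1}(j)\ne I$ for all $j\in[3]$, and each triple $\mathbf A'$ obtained by adding each of the $p$ cliques of $Y$ to one of $A_1,A_2,A_3$. For each such pair, run *Branch*$((\mathcal E_i^{\sigma(i)})_{i\in I})$.
> 6. Return any solution found in Line 4 or 5. If there is none, return **Reject**.

A clique meets at most one $V_j$, so Line 3 defines a weak partition of each list.

To describe *Branch*, fix the separation, $\sigma$ and $\mathbf A'$, and put $I_j=\sigma^{-1}(j)$. Every vertex of $Y$ is a terminal of $\mathbf A'$. The procedure receives lists $\mathcal F_i\subseteq\mathcal E_i^{\sigma(i)}$ and solves the instance $(G,\mathbf A',(\mathcal F_i)_{i\in I})$.

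For $j\in[3]$ and $Z\subseteq Y$, define the instance
$$\mathrm{Test}_j(Z)=\big(G[V_j\cup Z],\ \mathbf A',\ (\mathcal F_i|_{V_j})_{i\in I_j}\big).$$
In it, the vertices of $Y\setminus Z$ have been removed, while those of $Z$ cannot be deleted. By Lemma 8(1) it is a valid instance. It has fewer than $|I|$ lists, and we solve it by a recursive call to *Sep*.

Call $Z$ *$j$-blocking* if $\mathrm{Test}_j(Z)$ has no solution. Enlarging $Z$ keeps the lists and all conflict paths, so every superset in $Y$ of a $j$-blocking set is $j$-blocking.

> **Algorithm 3:** *Branch*$((\mathcal F_i)_{i\in I})$
> 1. If some list is empty, return **Reject**.
> 2. Let $K$ be the set of vertices of $Y$ that lie in $\bigcap\mathcal F_i$ for at least $\theta$ indices $i\in I$.
> 3. If $\mathrm{Test}_j(Y\setminus K)$ has a solution for every $j\in[3]$, lift the selected traces to members of the lists $\mathcal F_i$, choose arbitrary members for $i\in I_0$, and return this selection.
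> 4. Otherwise fix $j$ such that $Y\setminus K$ is $j$-blocking. Compute an inclusion-minimal $j$-blocking set $Z\subseteq Y\setminus K$.
> 5. For each $z\in Z$ and $i\in I$ such that $z$ lies in some but not all members of $\mathcal F_i$, run *Branch* with $\mathcal F_i$ replaced by $\{e\in\mathcal F_i:z\in e\}$.
> 6. Return any solution found. If there is none, return **Reject**.

**Lemma 14.** *If the tests are answered correctly, then Branch solves $(G,\mathbf A',(\mathcal F_i)_{i\in I})$. Including its recursive calls, it makes at most $(sk+1)^{k\ell}\,(3+s\lceil\log(n+1)\rceil)$ tests, where $n=|V(G)|$.*

*Proof.* By Lemma 8(2), every call in Line 5 decreases $\sum_i\mathrm{sl}(\mathcal F_i)$. The recursion thus has depth at most $k\ell$, and we may use induction on this sum.

*Soundness.* Let $\mathbf e$ be returned in Line 3. Then $S(\mathbf e)$ contains $K$. For each $j\in[3]$ it also contains an $\mathbf A'$-separator of $G[V_j\cup(Y\setminus K)]$. By Lemma 6(3), $\mathbf e$ is a solution. A solution found in Line 5 is also a solution for the original lists.

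*Completeness.* Suppose that a solution $\mathbf e$ exists and that Line 4 is reached. Only the sets $e_i$ with $i\in I_j$ meet $V_j$, so
$$S(\mathbf e)\cap V_j=S\big((e_i\cap V_j)_{i\in I_j}\big).$$
If $S(\mathbf e)$ were disjoint from $Z$, this set would meet every conflict path of $G[V_j\cup Z]$. That is impossible, since $Z$ is $j$-blocking.

Hence there is a vertex $z\in Z\cap S(\mathbf e)$. At least $\theta$ indices satisfy $z\in e_i$. Since $z\notin K$, fewer than $\theta$ satisfy $z\in\bigcap\mathcal F_i$. Choose $i$ with $z\in e_i\setminus\bigcap\mathcal F_i$. Line 5 considers the pair $(z,i)$, and $\mathbf e$ is still a solution in that branch. By induction the branch succeeds.

*Number of tests.* A minimal $j$-blocking set $Z$ consists of terminals and is disjoint from all list members of $\mathrm{Test}_j(Z)$. That instance has no solution, but it has one after any $z\in Z$ is removed. Theorem 12 gives $|Z|<s$. The recursion tree therefore has at most $(sk+1)^{k\ell}$ nodes.

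It remains to implement Line 4. Write $Y\setminus K=\{z_1,\dots,z_h\}$ and start with $Z=\emptyset$. We maintain that $Z\cup\{z_1,\dots,z_h\}$ is $j$-blocking. By binary search, find the least $h'\le h$ for which $Z\cup\{z_1,\dots,z_{h'}\}$ is $j$-blocking. If $h'=0$, stop. Otherwise add $z_{h'}$ to $Z$, set $h=h'-1$, and repeat.

The final set $Z$ is $j$-blocking. Removing any of its elements leaves a subset of a set that was not $j$-blocking when that element was added. So $Z$ is minimal. There are $|Z|+1\le s$ searches, each with at most $\lceil\log(n+1)\rceil$ tests. Line 3 uses three more. ∎

*Proof of Theorem 11.* We prove that *Sep* is correct by induction on $(|I|,M)$ in lexicographic order. Calls in Line 4 have smaller size, and tests have fewer lists, so all are answered correctly. Every $\mathbf A'$-separator is an $\mathbf A$-separator. Hence any returned selection is a solution.

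Conversely, let $\mathbf e$ be a solution, and define $\sigma$ by $e_i\in\mathcal E_i^{\sigma(i)}$. If $\sigma$ is constant with value in $[3]$, then Line 4 succeeds. Otherwise Line 5 considers $\sigma$. Take a separation $(S(\mathbf e);C_1,C_2,C_3)$ as in Lemma 6(1). Each of the $p$ cliques of $Y$ lies in $C_a\cup S(\mathbf e)$ for some $a$; add it to this $A_a$. Then $S(\mathbf e)$ is a separator for the resulting triple $\mathbf A'$, and *Branch* succeeds by Lemma 14.

For the running time, let $n$ be the number of vertices of the initial graph. One execution of Line 5 makes at most
$$g=4^k\,3^p\,(sk+1)^{k\ell}\,(3+s\lceil\log(n+1)\rceil)\le2^{O(p+k^3\ell^2\log(k+1))}\log(n+2)$$
tests. Consider an instance with at most $r$ lists and size $M$. We claim that it generates at most $(2g+2)^rM^2$ calls of *Sep* that pass Line 1.

This is clear if the instance itself stops in Line 1. Otherwise $r,M\ge1$. The calls in Line 4 have sizes $M_j\le M/2$ with $\sum_jM_j\le M$, so $\sum_jM_j^2\le M^2/2$. Each test has at most $r-1$ lists and size at most $M$. By induction, the number of calls is at most
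$$1+\tfrac12(2g+2)^rM^2+g(2g+2)^{r-1}M^2\ \le\ (2g+2)^rM^2.\tag{1}$$

The work in each such call, including subcalls that stop in Line 1, is $g$ times a polynomial. Finally, $(\ln x)^k\le k!\,x$ for $x\ge1$, so $(2g+2)^{k+1}\le2^{O(pk+k^4\ell^2\log(k+1))}\,\mathrm{poly}(n)$. ∎

## 5 Combinatorial Statements

### 5.1 Semi-Ladders (Lemma 8)

*Proof of Lemma 8.* Statement (1) is immediate for subfamilies. In a semi-ladder of $\mathcal E|_U$, all elements $v_i$ lie in the last set, and hence in $U$. Replacing each trace by a member of $\mathcal E$ that induces it gives a semi-ladder of $\mathcal E$.

For (2), take a longest semi-ladder of the subfamily. Prepend the element $v$ and a member of $\mathcal E$ that omits $v$.

For (3), note that the elements of a semi-ladder are distinct, and so are its sets. If its length were at least $c+d$, then the $c$ edges $e_{d+2},\dots,e_{d+c+1}$ would all contain $v_1,\dots,v_{d+1}$. ∎

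### 5.2 Minimal Blocking Sets Are Small (Theorem 12)

Each $z\in Z$ comes with a selection that fails only because of $z$, and with a path that witnesses this failure. Rerouting through cliques forces many of these selections to meet a given path first at the same vertex. Those vertices then form a long semi-ladder.

*Proof of Theorem 12.* Suppose that $|Z|\ge s$. For each $z\in Z$, fix a solution $\mathbf e^z$ in $G-z$. It is not a solution in $G$. By Lemma 6(2), some conflict path $P_z$ with no inner terminal avoids $S(\mathbf e^z)$. This path must contain the terminal $z$, so $z$ is one of its ends. Orient it from $z$, and let $y_z$ be its last vertex. Fix $a(z)\ne b(z)$ with $z\in A_{a(z)}$ and $y_z\in A_{b(z)}$.

Form an auxiliary graph on $Z$ by joining $z$ to $y_z$ whenever $y_z\in Z\setminus\{z\}$. No subgraph of it has more edges than vertices, so it is $3$-colourable. Hence it has an independent set $\{z_1,\dots,z_{s'}\}$ of size $s'\ge|Z|/9$ on which $a(z)$ takes a constant value $a$. Write
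$$P_i=P_{z_i},\qquad \mathbf e^{z_i}=(e^i_\alpha)_{\alpha\in I},\qquad U_i=S(\mathbf e^{z_i}).$$

For $i\ne h$, the terminal $z_i$ is neither an end nor an inner vertex of $P_h$. So $P_h$ is a conflict path of $G-z_i$, and it meets $U_i$. Let $x_{i,h}$ be the first vertex of $P_h$ in $U_i$. This vertex lies in at least $\theta$ of the sets $e^i_\alpha$. It lies in fewer than $\theta$ of the sets $e^h_\alpha$, because $P_h$ avoids $U_h$. We can therefore fix an index $\kappa(i,h)\in I$ with
$$x_{i,h}\in e^i_{\kappa(i,h)}\setminus e^h_{\kappa(i,h)}.\tag{2}$$

**Claim.** *If $i,j,h$ are distinct and $\kappa(i,h)=\kappa(i,j)$, then $x_{i,h}$ does not come strictly before $x_{j,h}$ on $P_h$.*

Suppose that it does. By (2), the vertices $x_{i,h}$ and $x_{i,j}$ lie in a common clique, so they are equal or adjacent. Follow $P_h$ from $z_h$ to $x_{i,h}$, move to $x_{i,j}$, and follow $P_j$ to its last vertex. This is a walk from $A_a$ to some $A_b$ with $b\ne a$.

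The walk avoids $U_j$: its first part ends before $x_{j,h}$, and its second part lies on $P_j$. It also avoids $z_j$. Indeed, $z_j$ is not on $P_h$, and $x_{i,j}\ne z_j$ because no list member meets $Z$. So $G-z_j$ has a conflict path that avoids $U_j$. This contradicts the choice of $\mathbf e^{z_j}$ and proves the claim.

Colour each pair $i<j$ in $[s']$ with $(\kappa(i,j),\kappa(j,i))$. There are at most $q$ colours. Put $r=\ell+3$, so that $s'\ge q^{qr}$. By the standard multicolour Ramsey bound, there are $r$ indices all of whose pairs have the same colour $(\alpha,\beta)$. Rename these indices $1,\dots,r$, keeping their order.

Let $i<h<r$. Since $\kappa(i,h)=\kappa(i,r)=\alpha$, the claim shows that $x_{i,h}$ is not before $x_{r,h}$ on $P_h$. Since $\kappa(r,h)=\kappa(r,i)=\beta$, it also shows that $x_{r,h}$ is not before $x_{i,h}$. Thus $x_{i,h}=x_{r,h}$ for every $i<h$. Call this vertex $x_h$.

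By (2), for $2\le h\le r-1$ we have $x_h\notin e^h_\alpha$, and $x_h\in e^i_\alpha$ for all $i<h$. The elements $x_{r-1},\dots,x_2$ and the sets $e^{r-1}_\alpha,\dots,e^1_\alpha$ form a semi-ladder of length $r-2=\ell+1$ in $\mathcal E_\alpha$. This contradicts $\mathrm{sl}(\mathcal E_\alpha)\le\ell$. ∎

### 5.3 From Fractional Covers to $\theta$-Covers (Theorem 2)

We use the sampling theorem of Vapnik and Chervonenkis. VC dimension was previously used to compare fhw and ghw in [10].

**Proposition 15 ([19]).** *There is an absolute constant $c_0$ with the following property. Let $\mathcal R$ be a family of subsets of a finite probability space, with VC dimension at most $D\ge1$. Let $0<\eta\le1/2$, and let $L\ge c_0D\eta^{-2}\log(D/\eta)$ be an integer. Then there is a multiset of $L$ points in which the relative frequency of each set in $\mathcal R$ is within $\eta$ of its probability.*

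*Proof of Theorem 2.* Put $\ell=c+d-1$, and let $\mathcal R$ consist of the sets $\{e\in E(H):v\in e\}$ for $v\in V(H)$. Suppose that $\mathcal R$ shatters edges $e_1,\dots,e_{h+1}$. Then for each $i\in[h]$ some vertex lies in exactly those $e_j$ with $j>i$, which gives a semi-ladder of length $h$. So $\mathcal R$ has VC dimension at most $\ell+1$.

Put $k'=k+\varepsilon/3$ and $\eta=\varepsilon/(3k(k+1))$, so that $\eta\le1/k-1/k'$. Choose $L$ as in Proposition 15 with $D=\ell+1$, bounded by a computable function of the parameters. Let $\theta=\lceil L/k'\rceil$.

Let $U\neq\emptyset$ satisfy $\rho^*(U)\le k$. Normalise an optimal fractional cover of $U$ to a probability distribution on $E(H)$. Each $v\in U$ lies in a random edge with probability at least $1/k$. In the multiset given by Proposition 15, it lies in at least $L/k'$ edges, and hence in at least $\theta$. So $\rho_\theta(U)\le L$. It follows that $\mathrm{fhw}(H)\le k$ implies $\mathrm{ghw}_\theta(H)\le L$.

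Now apply Theorem 9 with $L$ in place of $k$. A rejection shows that $\mathrm{fhw}(H)>k$. Otherwise, dividing each returned $\theta$-cover by $\theta$ gives a fractional cover of weight at most $(3L-1)/\theta<3k'=3k+\varepsilon$. ∎

## 6 Discussion & Future Work

**The best ratio.** Theorem 4 excludes width $k+o(k)$, but it does not exclude any fixed ratio above $1$. We do not know whether ratio $2$, or $1+\varepsilon$ for each fixed $\varepsilon$, is possible in FPT time.

**Parameterising by the width alone.** In a $(2,d)$-hypergraph with $d\ge1$, a set with fractional cover number at most $w\ge2$ has cover number $O(w\log(wd))$ [13]. Theorem 3 therefore yields ghw $O(k^2\log(2kd))$ in time $f(k)\,\mathrm{poly}(H)$, even when $d$ is not a parameter. It remains open whether fhw has a constant-factor FPT approximation on all hypergraphs. Example 13 shows that Theorem 12 does not extend to that setting.

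**Running time.** The exponent in Theorem 1 inherits the Ramsey bound of Theorem 12. A better bound on minimal blocking sets would improve the running time without any change to the algorithm.

## A Fractional Hypertree Width of Arbitrary Hypergraphs (Theorem 3)

Let $H$ have $m$ edges and primal graph $G$. Put $p=36k^2$ and $R=4k(\lfloor\log m\rfloor+1)$. Linear programming computes $\rho^*$ in polynomial time. An independent subset of a set $U$ has at most $\rho^*(U)$ vertices.

Three ideas below come from [5]: covering a separator by few bags, branching on neighbourhoods, and rounding a linear program at $1/2$. There they take time $n^{O(k)}$. To obtain FPT time, we combine them with the divide-and-conquer scheme of Section 4.2 and with weight doubling in the style of [4].

**Lemma 16.** *Let $Y\subseteq V(H)$ satisfy $\rho^*(Y)\le p$. In time $(3R)^p\,\mathrm{poly}(H,k)$ one can list at most $(3R)^p$ weak partitions $(Y_0,Y_1,Y_2,Y_3)$ of $Y$, each with $\rho^*(Y_0)\le2k$, such that the following holds. For every separation $(S;C_1,C_2,C_3)$ of $G[Y]$ with $\rho^*(S)\le k$, some listed partition has $Y_a\subseteq C_a\cup S$ for all $a\in[3]$.*

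*Proof.* Start with $Y_0=Y$ and the other parts empty. If $\rho^*(Y_0)\le2k$, output the current partition.

Otherwise, give every edge weight $1$ and repeat the following step $R$ times. Pick a vertex of $Y_0$ whose incident edges carry less than a $1/(2k)$ fraction of the total weight, and double the weights of these edges. Such a vertex exists, since otherwise rescaling the weights would give a fractional cover of $Y_0$ of weight $2k$.

The final total weight is at most
$$m\,(1+1/(2k))^R<2^{R/(4k)}\cdot2^{3R/(4k)}=2^{R/k}.$$
So every edge contains fewer than $R/k$ of the $R$ picked vertices, counted with multiplicity. Summing the covering constraints of these vertices shows that the set $Z$ of picked vertices has $\rho^*(Z)>k$.

Branch over all $v\in Z$ and $a\in[3]$: move $v$ and its neighbours in $Y_0$ to $Y_a$, and continue recursively. The vertices $v$ chosen along a branch are independent, so the depth is at most $p$.

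Finally, fix a separation as in the statement. At every branching step $Z\not\subseteq S$, so some $v\in Z$ lies in some $C_a$. Its neighbours in $Y$ lie in $C_a\cup S$. The branch $(v,a)$ therefore preserves the required inclusions. ∎

**Lemma 17.** *Suppose we are given a TD $(T,\mathbf B)$ of $H$ of fhw at most $p$, and an induced subgraph $G'$ of $G$ with terminals $\mathbf A$. In time $2^{O(k^3\log(k+1))}\,\mathrm{poly}(H,T)$ one can find an $\mathbf A$-separator of $G'$ with $\rho^*\le12k^2-4k$, or conclude that there is none with $\rho^*\le k$.*

*Proof.* We define a procedure *App*$(G',\mathbf A,X,r)$ for $X\subseteq V(T)$ and $0\le r\le k$. A *witness* for a call is a pair $(S,X^*)$ such that

- $S$ is an $\mathbf A$-separator of $G'$ with $\rho^*(S)\le k$;
- $X^*\subseteq X$ and $|X^*|\le r$;
- all non-terminals of $S$ lie in $\mathbf B(X^*)$.

Put $\varphi(0)=2k$ and $\varphi(r)=(12r-4)k$ for $r\ge1$. We show by induction that any returned set is an $\mathbf A$-separator of $G'$ with $\rho^*\le\varphi(r)$, and that a set is returned whenever a witness exists.

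*The case $r=0$ or $X=\emptyset$.* For a non-negative edge weighting $\gamma$, write $\gamma[u]=\sum_{e\ni u}\gamma(e)$. Use linear programming to find a weighting of total at most $k$ such that $\gamma[u]+\gamma[v]\ge1$ whenever $u$ and $v$ are the ends of a conflict path with no inner terminal. Here $u=v$ is allowed. If there is no such weighting, reject. Otherwise return the terminals $u$ with $\gamma[u]\ge1/2$.

The returned set is a separator by Lemma 6(2), and $2\gamma$ covers it. If $(S,X^*)$ is a witness, then $S$ consists of terminals. It contains an end of each such path, so an optimal fractional cover of $S$ is feasible.

*The remaining case.* Apply Lemma 5(1) to $G'$, with weight $1$ on the nodes of $X$ and $0$ elsewhere. Let $(Y;V_1,V_2,V_3)$ be the separation, and put $X_j=X\cap D_j$. Try all of the following, and reject if none succeeds.

(a) For each $j\in[3]$, run *App*$(G',\mathbf A,X_j,r)$ and return its output if it succeeds.

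(b) Consider each partition of $Y$ from Lemma 16, and all $r_1,r_2,r_3\in\{0,\dots,r-1\}$ with sum at most $r$. Put $A'_a=A_a\cup Y_a$. For $j\in[3]$, compute
$$S_j=\mathit{App}\big(G'[V_j\cup(Y\setminus Y_0)],\ \mathbf A',\ X_j,\ r_j\big).$$
If all three calls succeed, return $Y_0\cup S_1\cup S_2\cup S_3$.

By Lemma 6(3), the set in (b) is an $\mathbf A'$-separator, and hence an $\mathbf A$-separator. If exactly $u$ of the $r_j$ are positive, its fractional cover number is at most
$$2k+\sum_j\varphi(r_j)=\Big(8-6u+12\sum_jr_j\Big)k\le\varphi(r).$$
The inequality holds because either $u\ge2$, or $\sum_jr_j\le r-1$.

Now let $(S,X^*)$ be a witness. If $X^*\subseteq X_j$ for some $j$, then (a) succeeds. Otherwise all the numbers $r_j=|X^*\cap X_j|$ are less than $r$. By Lemmas 6(1) and 16, some listed partition makes $S$ an $\mathbf A'$-separator. In the $j$-th call of (b), all non-terminals lie in $V_j$, so they occur only in bags of $D_j$. The restriction of $S$, together with $X^*\cap X_j$, is therefore a witness for that call. So (b) succeeds.

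*The initial call.* Run *App*$(G',\mathbf A,V(T),k)$. Let $S$ be a separator with $\rho^*(S)\le k$. Root $T$. Repeatedly choose a vertex $v\in S$ outside all selected bags such that the top node of $T_v$ is deepest, and select that node. The subtrees $T_v$ of the chosen vertices are pairwise disjoint, so these vertices are independent. Hence at most $k$ nodes are selected. Their bags cover $S$, so a witness exists.

*Running time.* We have $|X_j|\le|X|/2$ and $\sum_j|X_j|\le|X|$. Step (b) makes at most $g=3k^3(3R)^p$ calls, all with smaller $r$. Inequality (1), with $M=|X|$, bounds the number of calls outside the base case by $(2g+2)^k|V(T)|^2$. Finally, $(2g+2)^{k+1}=R^{O(k^3)}\le2^{O(k^3\log(k+1))}\,\mathrm{poly}(m)$. ∎

*Proof of Theorem 3.* We show how to turn a TD of fhw at most $p$ into one of fhw at most $p-1$ with at most $|V(H)|$ nodes, or to reject correctly. The theorem then follows by iterative compression, as in the proof of Theorem 9.

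As in Algorithm 1, we recursively process connected sets $C$, starting from the components of $G$. The invariant is that $W=N(C)$ satisfies $\rho^*(W)\le24k^2$. Apply Lemma 16 to $W$, and keep the partitions with $\rho^*(Y_a)\le12k^2+k$ for all $a\in[3]$. For each of them, apply Lemma 17 to $G[C\cup W]$ with terminals $(Y_1,Y_2,Y_3)$. Reject if no separator is found.

Suppose that $\mathrm{fhw}(H)\le k$. Weight the cliques $e\cap W$ by an optimal fractional cover of $W$, and apply Lemma 5(2) to an optimal TD of $H[C\cup W]$. This gives a separation $(S;V_1,V_2,V_3)$ with $\rho^*(S)\le k$ and $\rho^*(W\cap V_a)\le12k^2$ for all $a$. Some listed partition has $Y_a\subseteq(W\cap V_a)\cup S$ for all $a$. This partition is kept, and $S$ is a separator for it. So the algorithm does not reject.

Now let $S'$ be a separator found for a partition $(Y_0,\dots,Y_3)$. Choose any $v\in C$ and put $X=S'\cup Y_0\cup\{v\}$. Then
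$$\rho^*(X)\le12k^2-4k+2k+1\le12k^2-k.$$
Create the bag $W\cup X$, which has $\rho^*\le36k^2-k\le p-1$.

For each component $C'$ of $G[C\setminus X]$, the set $N(C')\setminus X$ lies in $Y_1\cup Y_2\cup Y_3$ and in one component of $G[C\cup W]-X$. It therefore lies in a single $Y_a$, and $\rho^*(N(C'))\le24k^2$. We recurse on each $C'$. The proofs that the result is a TD and that there are at most $|V(H)|$ calls are the same as in Section 4.1. ∎

## B Hardness of Sublinear Additive Error (Theorem 4)

The problem Triangulating Coloured Graphs asks whether a graph $G$ with a colouring $\chi:V(G)\to[h]$ has a chordal supergraph in which $\chi$ is proper. Equivalently, it asks whether $G$ has a TD in which no bag contains two vertices of the same colour (see [6]). Parameterised by $h$, it is W[$t$]-hard for every $t$ [2].

*Proof of Theorem 4.* We may assume $h\ge2$. Search for an integer $b\ge1$ with $\delta(hb)<b$, which exists since $\delta(k)/k\to0$. Put $k=hb$. This is a computable function of $h$, and $k+\delta(k)<k+b$.

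The graph $H$ has *core* vertices $V(G)\times[b]$ and $Z=\{z_{a,i}:a\in[h],\,i\in[b]\}$. The only edges between core vertices join $(v,i)$ to $z_{\chi(v),i}$. Call two distinct core vertices *tied*, unless they are $(u,i)$ and $(v,j)$ with $u$ and $v$ distinct and non-adjacent in $G$. For each tied pair, add $2(k+b)$ new vertices adjacent to exactly that pair. This is the usual device for forcing a pair into a common bag.

Suppose that $G$ has a TD with no repeated colour in any bag. Replace each bag $B$ by $Z\cup(B\times[b])$. The vertices of $B\times[b]$ are matched to distinct vertices of $Z$. Adding one incident edge for each unmatched vertex of $Z$ gives a cover with $|Z|=k$ edges. Every tied pair lies in one of these bags, and so does every edge between core vertices. For each new vertex $w$ with neighbours $x$ and $y$, attach the leaf bag $\{w,x,y\}$ to a bag containing $x$ and $y$. Two edges cover it, and $k\ge2$. Hence $\mathrm{ghw}(H)\le k$.

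Conversely, suppose that $H$ has a TD $(T,\mathbf B)$ of fhw less than $k+b$. Since $H$ is a graph, every bag has fewer than $2(k+b)$ vertices. Let $x$ and $y$ be tied. If $T_x$ and $T_y$ were disjoint, every bag on the path between them would contain all common neighbours of $x$ and $y$. That is impossible, so $T_x$ meets $T_y$.

For $v\in V(G)$, let $T'_v$ be the intersection of the subtrees $T_x$ over all $x\in Z\cup(\{v\}\times[b])$. By the Helly property, $T'_v$ is a non-empty subtree, and $T'_u$ meets $T'_v$ whenever $uv\in E(G)$. These subtrees therefore define a TD of $G$.

Suppose that one of its bags contains distinct vertices $u$ and $v$ of the same colour $a$. Then the corresponding bag of $H$ contains
$$(\{u,v\}\times[b])\ \cup\ \{z_{a',i}:a'\ne a,\ i\in[b]\}.$$
This set is independent in $H$ and has $2b+(h-1)b=k+b$ vertices, which contradicts the bound on $\rho^*$. So $(G,\chi)$ is a yes-instance.

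Thus yes-instances give $\mathrm{ghw}(H)\le k$, and no-instances give $\mathrm{fhw}(H)\ge k+b>k+\delta(k)$. ∎
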